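\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\usepackage{theorem}
\theoremstyle{change}
\newtheorem{Thm}{Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
{\theorembodyfont{\rmfamily}
\newtheorem{Num}[Thm]{}
\newtheorem{Def}[Thm]{Definition}}
\newcommand{\proof}{\par\medskip\normalfont\emph{Proof. }}
\newcommand{\qed}{\ \hglue 0pt plus 1filll $\Box$}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Cen}{\mathrm{Cen}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ann}{\mathrm{Ann}}
\begin{document}

\title{{\bf Being a Lie group is essentially\\ an algebraic property}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a connected Lie group whose Lie algebra has no abelian direct
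summand. We prove that every path connected Polish group which is abstractly
isomorphic to $G$ is itself a Lie group, and that the condition on the Lie
algebra is necessary. For centerless semisimple $G$, the isomorphism is a
homeomorphism up to field automorphisms of $\CC$. The proof leads to Polish
fields, and we show that these can be wild: there is an infinite dimensional
complete metrizable complex algebra which is a field. This solves the
Gelfand--Mazur problem for $F$-algebras in the negative.
\end{abstract}

That the group law of a simple Lie group controls its topology was discovered
by Cartan \cite{Car}, van der Waerden \cite{vdW} and Freudenthal \cite{Freu},
who compared Lie groups with Lie groups. Kallman \cite{Ka}, for compact
groups, and Kramer \cite{Kr}, in general, showed that a centerless semisimple
Lie group has only one locally compact $\sigma$-compact group topology, up to
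field automorphisms acting on the complex factors. Braun, Hofmann and Kramer
\cite{BHK} proved uniqueness among all Polish group topologies, provided that
the center is finite and there are no complex factors.

Beyond this point, uniqueness breaks down. The field $\CC$ is isomorphic to
$\CC_p$, so complex groups carry totally disconnected Polish topologies
\cite[1.4]{BHK}. Derivations of $\RR$ give discontinuous automorphisms of
groups as simple as $\RR^3\rtimes\mathrm{SO}(3)$, see Tits \cite{Tits}. The
additive group $\RR$ is even isomorphic to the Hilbert space $\ell^2$.
For a general Lie group we therefore ask a different question, in the spirit
of Hilbert's fifth problem: does the abstract group force a topology to be
locally Euclidean? Among path connected Polish groups there is a complete
answer. The last example is the only obstruction.

\medskip\noindent\textbf{Theorem A}
{\em Let $G$ be a connected Lie group. Every path connected Polish group
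abstractly isomorphic to $G$ is a Lie group if and only if the Lie algebra of
$G$ has no nonzero abelian direct summand.}

\medskip
In the locally compact setting, Kramer handles complex groups by means of the
classification of locally compact fields. One would like to know, in the same
way, that $\RR$ and $\CC$ are the only path connected Polish fields. For
fields which are topological algebras over $\CC$, this is the question whether
the Gelfand--Mazur theorem holds for all $F$-algebras. It holds for locally
convex and for locally bounded $F$-algebras. The general case has been
discussed since the work of \.Zelazko \cite{Zel}, see also Dales
\cite[Section 2.2]{Dales}, and to our knowledge it has remained open.
Williamson \cite{Wil} made $\CC(t)$ into a metrizable algebra which is not
complete, and Waelbroeck \cite{Wael} made it into a complete algebra which is
not metrizable. We show that both properties can be had at once in a larger
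field.

\medskip\noindent\textbf{Theorem B}
{\em There is a separable complex $F$-algebra of infinite dimension which is
a field.}

\medskip
Theorem A survives because such a field must have uncountably many square
classes. The precise results are Theorems \ref{Completion} and
\ref{RorC} for fields, and Theorems \ref{Semisimple}, \ref{ModCenter} and
\ref{Main} for groups. Theorem B is contained in Corollary~\ref{GM}.

\begin{Num}\textbf{Notation}
Topological groups and rings are Hausdorff, and fields are commutative.
A \emph{Polish ring} is a topological ring whose topology is separable and
completely metrizable. Polish fields and Polish modules (with jointly
continuous action) are defined likewise. An \emph{$F$-algebra} is a real or
complex algebra with a complete metrizable vector space topology and
continuous multiplication. A \emph{continuum} is a compact connected space
with more than one point. A subset of a Polish space is \emph{analytic} if it
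is a continuous image of a Polish space. Countable unions and intersections of
analytic sets are analytic, and so is the subgroup generated by an analytic
set.

Lie groups are real, finite dimensional and second countable. We write
$\Cen(G)$ for the center and $G'$ for the abstract commutator group. Instead
of an abstract isomorphism onto a Lie group $G$, we consider a second group
topology $\tau$ on $G$. Topological terms which do not mention $\tau$ then
refer to the Lie topology. Centralizers are closed in both topologies. If a
normal subgroup is closed in both, the quotient inherits both. The quotient of
a Polish topology $\tau$ is Polish and is again denoted by $\tau$.
\end{Num}

We shall use the following standard facts.

\begin{Thm}[Automatic continuity]\label{Auto}
\ \\
{\rm(i)} A homomorphism of Polish groups with analytic graph is continuous.
A continuous surjective homomorphism of Polish groups is open.\\
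{\rm(ii)} An analytic subgroup of countable index in a Polish group is open.\\
{\rm(iii)} A separately continuous biadditive map of abelian Polish groups is
continuous.\\
{\rm(iv)} The multiplicative group of a Polish field is a Polish group.

\proof
See Kechris \cite{Kec}: 14.12 and 9.10 for (i), 21.6 and 9.9 for (ii), and
9.15 for (iv). By \cite[8.51]{Kec}, a map as in (iii) is jointly continuous at
some point, and hence everywhere by biadditivity.
\qed
\end{Thm}

\begin{Def}\label{BD}
A metrizable space has \emph{bounded dimension} if there is a common finite
bound for the covering dimensions of its compact subsets. Countable spaces
have this property. It passes from $Y$ to $X$ if there is a continuous
injection $X\to Y$. For a continuous map $f$ between compact metrizable
spaces, the dimension of the domain is at most the dimension of the image plus
the largest dimension of a fiber \cite[Thm.~VI.7]{HW}. Hence a Polish group
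$\Gamma$ has bounded dimension if, for some closed normal subgroup $N$, both
$N$ and $\Gamma/N$ have bounded dimension.
\end{Def}

\begin{Thm}[Gleason--Palais]\label{GP}
A path connected Polish group $\Gamma$ of bounded dimension is a Lie group.

\proof
The path components of open sets form a basis for a finer, locally path
connected group topology with the same paths. By Gleason and Palais
\cite[Sections 3 and 7]{GP}, a locally path connected group whose compact
metrizable subsets have uniformly bounded dimension is a Lie group. So
$\Gamma$ is the continuous bijective image of a connected Lie group, and
Theorem~\ref{Auto}(i) applies.
\qed
\end{Thm}

We begin with fields. The completion of a topological field is a ring which
may have zero divisors. The idea of the next proof is to keep only those
elements of the completion which are approximated very well by elements of
small complexity. It is modeled on the quasianalytic classes of Bernstein and
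of Gonchar \cite{Gon}, which consist of functions with very good polynomial or
rational approximations.

\begin{Thm}\label{Completion}
Let $F$ be a metrizable topological field, with continuous inversion, which is
the union of compact sets $X_0,X_1,\ldots$ Then there is a Polish field $K$
which contains $F$ as a dense subfield and induces the given topology on each
$X_n$.

\proof
Let $A$ be the completion of the topological ring $F$, with a complete
translation invariant metric $d$. We choose inductively compact sets
$C_0\subseteq C_1\subseteq\cdots$ in $F$, with $C_n=-C_n$ and
$X_n\cup\{0\}\subseteq C_n$, such that
\begin{equation}\label{eqC}
C_n+C_n,\qquad C_nC_n,\qquad
\{c^{-1}\mid c\in C_n,\ d(c,0)\geq\tfrac1{n+1}\}
\qquad\text{lie in } C_{n+1}.
\end{equation}
This is possible because these three sets are compact. We put $C_n=\{0\}$ for
$n<0$. Next we choose a basis $W_0\supseteq W_1\supseteq\cdots$ of closed
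symmetric neighborhoods of $0$ in $A$ such that
\begin{equation}\label{eqW}
W_{n+1}+W_{n+1}+W_{n+1},\qquad W_{n+1}W_{n+1},\qquad C_nW_{n+1}
\qquad\text{lie in } W_n.
\end{equation}
The last condition can be met since $C_n$ is compact. For $n,m\geq0$ let
\[
E(n,m)=C_{n-m}+W_{n+m}.
\]
These sets are closed in $A$, symmetric, and decreasing in $m$. From
(\ref{eqC}) and (\ref{eqW}) we get
\begin{equation}\label{eqE}
\begin{split}
E(n,m+1)+E(n,m+1)&\subseteq E(n,m),\\
E(n,m+2)\,E(n,m+2)&\subseteq E(n,m).
\end{split}
\end{equation}
Let $K$ be the set of all $x\in A$ such that, for each $m$, we have
$x\in E(n,m)$ for all sufficiently large $n$. By (\ref{eqE}) this is a subring
of $A$, and it contains $F$. Put
\[
U_m=K\cap\bigcap_{n\geq0}E(n,m).
\]
For $m\geq1$ we have $U_m\subseteq E(0,m)=W_m$. So the $U_m$ form a basis at
$0$ for a metrizable group topology on $K$ which is finer than that of $A$.

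\medskip\noindent\emph{$K$ is a topological ring.}
Multiplication is continuous at $(0,0)$ by (\ref{eqE}). Let $x\in K$ and
$m\geq0$. Choose $n_0$ with $x\in E(n,m+2)$ for $n\geq n_0$, and then
$m'\geq m+2$ with $xW_{m'}\subseteq W_{n_0+m}$. If $y\in U_{m'}$, then
$xy\in E(n,m)$ holds for $n\geq n_0$ by (\ref{eqE}), and for $n<n_0$ because
$xy\in W_{n_0+m}$. Thus $xU_{m'}\subseteq U_m$.

\medskip\noindent\emph{$K$ is complete.}
A Cauchy sequence $(x_j)$ in $K$ has a limit $x$ in $A$. Given $m$, the
difference $x-x_j$ lies in the closed set $\bigcap_nE(n,m+1)$ for all large
$j$. By (\ref{eqE}), $x\in E(n,m)$ for large $n$. Hence $x\in K$, and
$x_j\to x$ in $K$.

\medskip\noindent\emph{The two topologies agree on $C_r$.}
Let $c,c'\in C_r$ with $c-c'\in W_{r+2m}$. Then $c-c'\in W_{n+m}$ for
$n\leq r+m$, and $c-c'\in C_{r+1}\subseteq C_{n-m}$ for $n>r+m$. Hence
$c-c'\in U_m$.

\medskip\noindent\emph{$F$ is dense.}
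Let $x\in K$ and $m\geq0$, and choose $n$ such that $x\in E(j,m+1)$ for all
$j\geq n$. Write $x=c+w$ with $c\in C_{n-m-1}$ and $w\in W_{n+m+1}$. For
$j\leq n$ we have $w\in W_{j+m}\subseteq E(j,m)$. For $j>n$ both $x$ and $c$
lie in $E(j,m+1)$, so that again $w\in E(j,m)$. Thus $x-c\in U_m$.
Since $F$ is $\sigma$-compact in $K$, it follows that $K$ is separable.

\medskip\noindent\emph{$K$ is a field.}
Let $0\neq x\in K$ and fix $m$. For large $n$ we have $x\in E(n,m+4)$, so we
can write
\[
x=c_n+w_n\qquad\text{with } c_n\in C_{n-m-1},\quad w_n\in W_{n+m+4}.
\]
The $c_n$ converge to $x\neq0$ in $A$. Therefore (\ref{eqC}) gives
$c_n^{-1}\in C_{n-m}$ for large $n$. We have
$c_{n+1}-c_n=w_n-w_{n+1}\in W_{n+m+3}$, and two applications of (\ref{eqW})
show that
\[
c_n^{-1}-c_{n+1}^{-1}=c_{n+1}^{-1}\,c_n^{-1}\,(c_{n+1}-c_n)\in W_{n+m+1}.
\]
Now $W_{j+1}+W_{j+2}+\cdots+W_{j+r}\subseteq W_j$ for all $j,r$. Hence
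$c_n^{-1}-c_{n'}^{-1}\in W_{n+m}$ for all $n'>n$. So the $c_n^{-1}$ converge
in $A$ to an element $y$ with $xy=1$, and
$y\in c_n^{-1}+W_{n+m}\subseteq E(n,m)$ for large $n$. The inverse $y$ of $x$
does not depend on $m$, whence $y\in K$.
\qed
\end{Thm}

\begin{Cor}\label{GM}
Over each of $\RR$ and $\CC$ there is a separable $F$-algebra of infinite
dimension which is a field.

\proof
Let $k=\RR$ or $\CC$. Following Williamson \cite{Wil}, we give $F=k(t)$ the
topology of convergence in measure on $[0,1]$. This is a metrizable ring
topology. Inversion is continuous, because a nonzero rational function is
nonzero almost everywhere and every sequence converging in measure has a
subsequence converging almost everywhere.

Let $X_n$ consist of all $p/q$, where $p$ and $q$ have degree at most $n$, the
coefficients of $p$ have absolute value at most $n$, and the largest absolute
value of a coefficient of $q$ is $1$. Convergence of such pairs $(p,q)$
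implies convergence of $p/q$ outside a finite set. So $X_n$ is compact, and
$F=\bigcup X_n$. Let $K$ be the field given by Theorem~\ref{Completion}. Since
$X_1$ contains the closed unit ball of $k$, the inclusion $k\to K$ is
continuous. Hence $K$ is an $F$-algebra over $k$, and it contains $k(t)$.
\qed
\end{Cor}

Connected fields of positive characteristic were constructed by Waterman and
Bergman \cite{WB}. Theorem~\ref{Completion} provides Polish ones.

\begin{Cor}\label{CharP}
Every countable field $k$ is contained in a contractible Polish field.

\proof
Consider the ring of measurable functions $[0,1]^{\mathbb N}\to k((T))$,
modulo null sets, with convergence in measure. The elements
\[
z_s(u)=\sum_{j\,:\,u_j\leq s}T^j,\qquad 0\leq s\leq\tfrac12,
\]
form a nonconstant path. Let $0=s_0<s_1<\cdots<s_r\leq\frac12$. Almost surely
$u_j>s_{r-1}$ for infinitely many $j$. So the conditional distribution of
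$z_{s_r}$, given $z_{s_0},\ldots,z_{s_{r-1}}$, has no atoms. Only countably
many elements of $k((T))$ are algebraic over a given countable subfield. By
induction, the values of $z_{s_1},\ldots,z_{s_r}$ are almost surely
algebraically independent over $k$.

Thus $k$ and the $z_s$ generate a field $F$ whose nonzero elements are nonzero
almost everywhere, and inversion is continuous as before. Substituting
$z_{s_1},\ldots,z_{s_r}$ into a fixed rational function over $k$ gives a
continuous map on the $\sigma$-compact set of all tuples $(s_1,\ldots,s_r)$ as
above. Hence $F$ is $\sigma$-compact. We apply Theorem~\ref{Completion}, with
the path as $X_0$. The resulting field contains a path $\gamma$ from $1$ to
$0$, and $(s,x)\mapsto\gamma(s)x$ is a contraction.
\qed
\end{Cor}

The next result shows that these fields are algebraically far from $\RR$ and
$\CC$. It is our substitute for local compactness in all that follows.

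\begin{Thm}\label{RorC}
Let $K$ be a Polish field which contains a continuum. Suppose that, for some
$n\geq2$, the $n$th powers have countable index in $K^*$ and $K$ contains an
element $\zeta\neq1$ with $\zeta^n=1$. Then $K$ is isomorphic to $\RR$ or
$\CC$ as a topological field.

\proof
Using affine maps, we see that any two points of $K$ lie in a continuum. In
particular $K$ is connected. By Pontryagin's theorem \cite{Pon}, a connected
locally compact field is $\RR$ or $\CC$, so it suffices to find a compact
neighborhood of $0$. Let $D$ be a continuum containing $0$ and $1$.

\medskip\noindent
Case (A): \emph{no continuum in $K^*$ contains both $1$ and $\zeta$.}
Let $C\subseteq K$ be a continuum containing $1$ and $\zeta$. For $x$ near
$0$, the sets $1-xD$ and $\zeta-xD$ lie in $K^*$. The union
\[
(1-xD)\cup(C-x)\cup(\zeta-xD)
\]
is a continuum containing $1$ and $\zeta$, so it contains $0$. Hence
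$x\in C$, and $C$ is a neighborhood of $0$.

\medskip\noindent
Case (B): \emph{some continuum $E\subseteq K^*$ contains $1$ and $\zeta$.}
By Theorem~\ref{Auto}, the $n$th powers form an open subgroup of $K^*$, and
$x\mapsto x^n$ is an open map. Its kernel is finite. So there is a continuous
$n$th root on some open neighborhood $N$ of $1$.

Let $Y=\{e^n\mid e\in E\}$. Call a continuous map $Y\to K^*$ a \emph{power}
if it is the $n$th power of a continuous map. The powers form a group, which
contains all continuous maps into $N$. The inclusion $Y\to K^*$ is not a
power. For if $g(y)^n=y$ with $g$ continuous, then $e\mapsto g(e^n)/e$ is a
continuous map from $E$ to the finite set of $n$th roots of unity, and it
takes different values at $1$ and $\zeta$.

We claim that the compact set $DY$ is a neighborhood of $0$. For $x$ near $0$
we have $(1-x/y)/(1-x)\in N$ for all $y\in Y$. Suppose that such an $x$ is not
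in $DY$. Since $0\in D$ and $1\in Y$, we have $x\neq0$, and for each $a\in D$
we obtain a continuous map
\[
f_a:Y\longrightarrow K^*,\qquad f_a(y)=\frac{ay-x}{a-x}.
\]
If $a'$ is near $a$, then $f_{a'}/f_a$ maps $Y$ into $N$, by compactness. The
class of $f_a$ modulo powers is therefore locally constant in $a$, and hence
constant. But $f_0=1$, whereas $f_1(y)=y\cdot(1-x/y)/(1-x)$ is not a power.
This is a contradiction.
\qed
\end{Thm}

We turn to groups. The first step of the next proof, which recovers the field
from a torus acting on a root group, is adapted from Kramer's treatment of
$\mathrm{PSL}_2(\CC)$ in \cite{Kr}.

\begin{Thm}\label{Complex}
Let $S\subseteq\mathrm{SL}_N(\CC)$ be a centerless complex simple Lie group,
realized as an algebraic matrix group defined over $\QQ$. The Polish group
topologies on $S$ are precisely the topologies induced from $K^{N\times N}$,
where $K$ is the field $\CC$ with a Polish field topology. If such a topology
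admits a continuum, then some field automorphism of $\CC$, applied to the
matrix entries, carries it to the Lie topology.

\proof
For $K$ as in the statement, $S$ is closed in $K^{N\times N}$ and its group
operations are polynomial. So we obtain a Polish group $S_K$.

Conversely, let $\tau$ be a Polish group topology on $S$. The centralizer of a
maximal unipotent subgroup is the root group $X=\{x(t)\mid t\in\CC\}$ of the
highest root. Thus $X$ is $\tau$-closed, and we transport its topology to
$(\CC,+)$. Every map $t\mapsto at$ with $a\neq0$ is induced by conjugation
with an element of a maximal torus, and is therefore continuous. By
Theorem~\ref{Auto}(iii) we obtain a Polish field $K$.

The conjugates of $X$ generate $S$. By Borel \cite[2.2]{Bor}, there are
$g_1,\ldots,g_r\in S$ such that
\[
\pi:K^r\longrightarrow S,\qquad
\pi(t_1,\ldots,t_r)=g_1x(t_1)g_1^{-1}\cdots g_rx(t_r)g_r^{-1}
\]
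is surjective. This map is continuous into $(S,\tau)$. Being polynomial, it is
also continuous into $S_K$. So the identity map between these two Polish
groups has analytic graph, and it is a homeomorphism by
Theorem~\ref{Auto}(i).

If $S_K$ contains a continuum, then some matrix entry maps it onto a continuum
in $K$. Since $K$ is algebraically closed, Theorem~\ref{RorC} gives an
isomorphism of topological fields $K\to\CC$. This is the required field
automorphism.
\qed
\end{Thm}

\begin{Thm}\label{Semisimple}
Let $S=S_1\times\cdots\times S_n$ be a connected centerless semisimple Lie
group with simple factors $S_i$, and let $\tau$ be a path connected Polish
group topology on $S$. Then an automorphism
$\alpha_1\times\cdots\times\alpha_n$ of $S$ carries $\tau$ to the Lie
topology, where $\alpha_i$ is induced by a field automorphism of $\CC$ if
$S_i$ is complex, and is the identity otherwise.

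\proof
Each $S_i$ is the centralizer of the other factors, and hence $\tau$-closed.
By Theorem~\ref{Auto}(i), $\tau$ is the product of its restrictions to the
$S_i$. In particular these restrictions are path connected. The complex
factors are covered by Theorem~\ref{Complex}. The remaining factors are
absolutely simple, and such a group has only one Polish group topology by
Braun, Hofmann and Kramer \cite[Thm.~A]{BHK}.
\qed
\end{Thm}

For general Lie groups we no longer try to identify $\tau$. We only bound its
dimension, by finding Polish rings which act on abelian sections of the group.

\begin{Lem}\label{Modules}
Let $P$ be a Polish ring which, as an abstract ring, is a finite dimensional
commutative real algebra. Suppose that $P$ has a faithful, finitely generated,
path connected Polish module. Then every finitely generated Polish $P$-module
has bounded dimension.

\proof
The primitive idempotents of $P$ split $P$ and all Polish modules
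topologically. So we may assume that $P$ is local. Its maximal ideal $\fp$
satisfies $\fp^r=0$ for some $r$, and $\fp=\{a\mid a^r=0\}$ is closed. Thus
$K=P/\fp$ is a Polish field, abstractly isomorphic to $\RR$ or $\CC$.

A finitely generated Polish module $W$ has a finite filtration by the closed
submodules $W_i=\{w\mid\fp^iw=0\}$. Each quotient $W_{i+1}/W_i$ is a finite
dimensional Polish vector space over $K$. By Theorem~\ref{Auto}(i) it is
homeomorphic to some $K^m$. If $W$ is nonzero and path connected, then the top
nonzero quotient shows that $K$ contains a nonconstant path. By
Theorem~\ref{RorC}, with $n=2$, the field $K$ is then homeomorphic to $\RR$ or
$\RR^2$. The claim now follows from the remarks in Definition~\ref{BD}.
\qed
\end{Lem}

We shall use twice Yamabe's theorem \cite{Yam} that a path connected subgroup
of a Lie group is the integral subgroup of a Lie subalgebra.

\begin{Lem}\label{Noncentral}
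Let $G$ be a connected centerless Lie group which is not semisimple, and let
$\tau$ be a path connected Polish group topology on $G$. Then $G$ has a closed
normal subgroup $V$ of positive dimension which is $\tau$-closed and has
bounded dimension with respect to $\tau$.

\proof
Among the nontrivial closed connected abelian normal subgroups of $G$, choose
$V$ of minimal dimension. The maximal torus of $V$ is normal in the connected
group $G$, hence central, hence trivial. So $V$ is a real vector space on
which $G$ acts irreducibly and nontrivially.

Let $I$ be the annihilator of $V$ in the group ring $\ZZ[G]$, and put
$E=\ZZ[G]/I\subseteq\End_\RR(V)$. The additive group $J\subseteq E$ generated
by the elements $g-1$, for $g\in G$, is path connected and therefore a real
subspace. It is a nonzero ideal in the real span of $E$, which is a simple
algebra because $V$ is irreducible. So $J=E$, the ring $E$ is a simple real
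algebra, and $V$ is a simple $E$-module.

The double centralizer $A$ of $V$ is an abelian normal subgroup of $G$ which
contains $V$ and is closed in both topologies. We write it additively. Each
element of $\ZZ[G]$ acts on $A$ continuously in both topologies. Hence
\[
W=\{a\in A\mid Ia=0\}
\]
is closed in both topologies, and it is an $E$-module containing $V$. Since
$1\in J$, each $w\in W$ is a sum of elements $\pm(g-1)w$. It follows that
every submodule of $W$ is path connected in both topologies. By Yamabe's
theorem, $W$ has finite length. So $W=V\oplus\tilde V$ for a finitely
generated submodule $\tilde V$. As groups, $V$ and $\tilde V$ are generated by
finitely many $G$-orbits, and hence they are $\tau$-analytic. The projection
of $W$ onto $\tilde V$ thus has $\tau$-analytic graph and is
$\tau$-continuous. Its kernel $V$ is $\tau$-closed.

For the rest of the proof we use only $\tau$. Let $R=\End_E(V)$, a finite
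dimensional real division algebra, and fix $0\neq v\in V$. The graph of
$f\in R$ is generated by the $G$-orbit of $(v,f(v))$, so $f$ is continuous.
The map $f\mapsto f(v)$ identifies $R$ with the closed subgroup
$\{w\in V\mid\Ann_E(v)w=0\}$, and so gives $R$ a Polish topology. For each
$e\in E$, the map $f\mapsto f(ev)=ef(v)$ is continuous. By
Theorem~\ref{Auto}(iii), the action $R\times V\to V$ is continuous. Then so is
the multiplication of $R$. The center of $R$ is closed, and $V$ is a faithful,
finitely generated, path connected Polish module over it.
Lemma~\ref{Modules} applies.
\qed
\end{Lem}

In a nilpotent group there is no such module, and the ring has to come from
commutators. The idea of recovering scalars from a bilinear map goes back to
Mal'cev and Myasnikov \cite{Mya}.

\begin{Lem}\label{SecondCenter}
Let $G$ be a connected Lie group with center $Z$, and let $\tau$ be a path
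connected Polish group topology on $G$. Then $B=\Cen(G/Z)$ has bounded
dimension with respect to $\tau$.

\proof
We write $B$ additively. The commutator induces a map $c:G\times B\to Z$ which
is a homomorphism in each variable and is continuous in both topologies. We
have $c(G,b)=1$ only for $b=0$. Since $G$ is generated by its $n$th powers,
for each $n\geq1$, the group $B$ is torsion free. The center of a connected
Lie group is compactly generated \cite[XVI.1.2]{Hoch}, so
$B\cong\RR^s\times\ZZ^l$ as a Lie group. Its identity component
$B_2=\bigcap_nnB$ is $\tau$-analytic of countable index, and hence
$\tau$-open. It suffices to treat $B_2$, and we may assume that $B_2\neq0$.

Let $B_1=G/\{g\in G\mid c(g,B_2)=1\}$. This is a connected abelian Lie group.
It is torsion free because $B_2$ is divisible, so it is a real vector space.
With respect to $\tau$, it is a path connected Polish group. The induced map
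$c:B_1\times B_2\to Z$ has the form $c=\exp\circ\beta$ for an $\RR$-bilinear
map $\beta$ into the Lie algebra of $Z$, and $\beta$ is nondegenerate in both
variables. We have
\[
\beta(x,y)=\beta(x',y')\quad\Longleftrightarrow\quad
c(x/n,y)=c(x'/n,y')\text{ for all }n\geq1.
\]
Division by $n$ is $\tau$-continuous on $B_1$ by Theorem~\ref{Auto}(i). So
this relation between $x,y,x',y'$ is $\tau$-closed. From now on we use only
$\tau$.

Let $R$ be the real algebra of all pairs
$(f,g)\in\End_\RR(B_1)\times\End_\RR(B_2)^{\mathrm{op}}$ such that
$\beta(fx,y)=\beta(x,gy)$ for all $x,y$. It acts faithfully on $B_1$, by
nondegeneracy. Fix real bases $a_1,\ldots,a_r$ of $B_1$ and $b_1,\ldots,b_s$
of $B_2$. The coordinates $a_i'=fa_i$ and $b_j'=gb_j$ identify $R$ with the
closed subgroup of $B_1^r\times B_2^s$ defined by the equations
$\beta(a_i',b_j)=\beta(a_i,b_j')$. So $R$ is a Polish group. Since
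\[
x'=fx\quad\Longleftrightarrow\quad
\beta(x',b_j)=\beta(x,b_j')\text{ for }j=1,\ldots,s,
\]
the action $R\times B_1\to B_1$ has closed graph. It is continuous by parts
(i) and (iii) of Theorem~\ref{Auto}. By symmetry the action on $B_2$ is
continuous, and hence so is the multiplication of $R$. The center $P$ of $R$
is closed and contains the real scalars. Both $B_1$ and $B_2$ are finitely
generated Polish $P$-modules, and $B_1$ is faithful and path connected. By
Lemma~\ref{Modules}, $B_2$ has bounded dimension.
\qed
\end{Lem}

\begin{Thm}\label{ModCenter}
Let $G$ be a connected Lie group and let $\tau$ be a path connected Polish
group topology on $G$. Then $G/\Cen(G)$ is a Lie group with respect to $\tau$.

\proof
Put $Z=\Cen(G)$. By Theorem~\ref{GP} it suffices to show that $G/Z$ has
bounded dimension with respect to $\tau$. We use induction on the dimension of
the Lie group $G$.

Suppose that $\dim Z>0$. The induction hypothesis, applied to $G/Z$, shows
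that $(G/Z)/\Cen(G/Z)$ has bounded dimension. By Lemma~\ref{SecondCenter}, so
does $\Cen(G/Z)$, and we are done.

If $Z$ is discrete, then $G/Z$ is centerless, because $G$ is connected. So we
may assume that $Z=1$. If $G$ is semisimple, we use Theorem~\ref{Semisimple}.
Otherwise let $V$ be as in Lemma~\ref{Noncentral}, and let $Y\subseteq G$ be
the preimage of $\Cen(G/V)$. By the induction hypothesis, applied to $G/V$,
the group $G/Y$ has bounded dimension. The adjoint representation of $G$ is
faithful. If we choose $g_1,\ldots,g_r\in G$ whose images span the same space
of matrices as $G$ does, then these elements have trivial common centralizer.
Hence
\[
Y\longrightarrow V^r,\qquad y\longmapsto([y,g_1],\ldots,[y,g_r])
\]
is injective. This map is $\tau$-continuous, so $Y$ has bounded dimension, and
therefore so has $G$.
\qed
\end{Thm}

It remains to deal with the center. The following is Theorem A.

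\begin{Thm}\label{Main}
For a connected Lie group $G$ with Lie algebra $\fg$, the following are
equivalent.\\
{\rm(i)} Every path connected Polish group topology on $G$ is a Lie group
topology.\\
{\rm(ii)} The Lie algebra $\fg$ has no nonzero abelian direct summand.

\proof
Assume (ii). Then the center of $\fg$ lies in $[\fg,\fg]$, which is the Lie
algebra of the integral subgroup $G'$. So $Z\cap G'$ has countable index in
$Z=\Cen(G)$. Let $\tau$ be a path connected Polish group topology on $G$, and
write $\Gamma=(G,\tau)$. By Theorem~\ref{ModCenter}, $\Gamma/Z$ is a Lie
group. The commutator map factors through a continuous map
$\Gamma/Z\times\Gamma/Z\to\Gamma$, so $G'$ is $\sigma$-compact in $\Gamma$.
Hence the closed subgroup $Z\subseteq\Gamma$ is $\sigma$-compact, and by
Baire's theorem it is locally compact. Being an extension of locally compact
groups, $\Gamma$ is locally compact.

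By Iwasawa's splitting theorem \cite[Thm.~11]{Iwa}, there are arbitrarily
small compact subgroups $N\subseteq\Gamma$ with the following property. There
are a connected Lie group $L$ and a continuous open epimorphism
$\psi:L\times N\to\Gamma$ with discrete kernel which is the identity on $N$.
Since $\Gamma/Z$ has no small subgroups, we may take $N\subseteq Z$. Then
$G'\subseteq\psi(L)$. The kernel of $\psi$ is countable, so $N\cap G'$ is
countable. Its index in $N$ is countable as well. Thus the compact group $N$
is countable, and hence finite. Therefore $\Gamma$ is a Lie group.

Now suppose that $\fg=\fg_1\oplus\RR$. Let $G_1$ and $T$ be the integral
subgroups of the two summands. Then $T$ is central and $G=G_1T$. The
intersection $G_1\cap T$ is countable, as one sees in the universal covering
group. Choose a countable divisible subgroup $T_0\subseteq T$ which contains
$G_1\cap T$ and all torsion elements of $T$. Then $T=T_0\times Q$ for a
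rational vector space $Q$ of dimension $2^{\aleph_0}$, and
$G=G_1T_0\times Q$. Since $Q\cong Q\times\ell^2$ as abstract groups, we obtain
an abstract isomorphism $G\cong G\times\ell^2$. The group on the right is path
connected and Polish, but not locally compact.
\qed
\end{Thm}

The fields $\CC_p$ show that path connectedness cannot be omitted. We do not
know whether it can be weakened to connectedness. For complex simple groups,
Theorem~\ref{Complex} reduces this to the question whether $\CC$ has a
connected Polish field topology without continua. Finally, Theorem~\ref{Main}
does not extend from Lie groups to their simple subgroups.

\begin{Cor}
The group $\mathrm{PSL}_2(\CC)$ has an abstractly simple subgroup which
carries a path connected Polish group topology that is not locally compact.

\proof
Let $K$ be the complex $F$-algebra from Corollary~\ref{GM}. As a field of
characteristic $0$ and cardinality $2^{\aleph_0}$, it embeds abstractly in
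$\CC$. The Polish group $\mathrm{PSL}_2(K)$ is simple. It is path connected,
since it is generated by two copies of $(K,+)$. These copies are closed, and a
topological vector space of infinite dimension is not locally compact.
\qed
\end{Cor}

\end{document}
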